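\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\p}{\partial}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\begin{document}

\title{The minimax rate for Laplace--Beltrami spectra\\ from random samples}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Laplace--Beltrami spectrum of an unknown manifold is usually approximated by the spectrum of a graph Laplacian on sample points. We determine the best accuracy that any method can reach. For $n$ independent uniform samples from an unknown closed $d$-dimensional submanifold of $\R^D$ of class $C^\beta$, $\beta\ge2$, the minimax error of each nonzero eigenvalue is of exact order
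\[
n^{-\frac{\beta}{d}-\frac12}+n^{-\frac{2(\beta-1)}{d}-\frac{2(\beta-1)}{4(\beta-1)+d_*}},
\]
where $d_*=d$ for $d\ge3$ and $d_*=d-1$ for $d\le2$. The upper bound holds for all $D$, and the lower bound for $D\ge4d+4$. No spectral gap is assumed and no logarithm is lost. In particular, the spectrum can be estimated polynomially faster than the manifold itself. If the sampling density is only known to be bounded above and below, this gain disappears and the minimax error is $n^{-\beta/d+o(1)}$.
\end{abstract}

\section{Introduction}

The eigenvalues $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ of the Laplace--Beltrami operator are among the basic invariants of a compact Riemannian manifold $\M$. They serve as shape descriptors, and together with the eigenfunctions they underlie the spectral methods of manifold learning. In these applications $\M$ is an unknown $d$-dimensional submanifold of $\R^D$, and one only has a random sample $X_1,\dots,X_n$ from it.

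The standard approximation is a graph Laplacian. Belkin and Niyogi \cite{BN} proved its spectral convergence for uniform samples. Shi \cite{Shi} gave a rate for the point integral method, about $n^{-1/(4d+14)}$ after optimizing the bandwidth, and pointed out that his estimate was not optimal. Up to logarithms, the rate for graph Laplacians was improved to $n^{-1/(2d)}$ in \cite{GGHS}, to $n^{-1/(d+4)}$ in \cite{CG}, and to $n^{-2/(d+4)}$ in \cite{CW,GLV}. Gaussian fluctuations of size $n^{-1/2}$ were found in \cite{LGLS}, and first-order expansions in \cite{BP}.

The known lower bounds concern weighted operators, which depend on an unknown sampling density. Garc\'ia Trillos, Li and Venkatraman \cite{GLV} showed that $n^{-2/(d+4)}$ is the minimax rate for eigenpairs in $H^1$ when the density is $C^2$. Chaubet and Divol \cite{CD} found the eigenvalue rate $n^{-4a/(4a+d)}+n^{-1/2}$ for a density of smoothness $a$ on a known manifold. Both lower bounds vary the density on a fixed manifold, so they do not apply to the Laplace--Beltrami spectrum. On the geometric side, a $C^\beta$ manifold can be estimated in Hausdorff distance at the rate $(\log n/n)^{\beta/d}$, which is optimal up to the logarithm \cite{AL}. The same rate holds for its volume measure \cite{Divol} and its geodesic distances \cite{ABL}. This suggests $n^{-\beta/d}$ as the natural limit for the spectrum.

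The purpose of this paper is to find the actual limit. For uniform samples it is smaller than $n^{-\beta/d}$ by a power of $n$, for every $d$ and $\beta$.

To explain why, write $\M$ as a normal graph $x\mapsto x+e(x)$ over a pilot estimate $\N$, and put $h=n^{-1/d}$. Then $e$ is of size $h^\beta$, and the two metrics differ by
\begin{equation}\label{eq:gamma}
\gamma_{ab}=-2\,e\cdot\II_{ab}+\p_ae\cdot\p_be,
\end{equation}
where $\II$ is the second fundamental form of $\N$. To first order an eigenvalue changes by a weighted integral of $\gamma$. Fresh samples reveal $e$ at random points, so the integral of the first term can be estimated with error $h^\beta n^{-1/2}$. The second term involves $\nabla e$, which is not observed. It can be read from the rare pairs of sample points at a distance $b\ll h$. There are about $n^2b^d$ of them, so the noise is $h^{2(\beta-1)}(n^2b^d)^{-1/2}$, while the bias is $b^{2(\beta-1)}$. Balancing the two gives the new exponent for $d\ge3$. For $d\le2$, nearly collinear triples do better than pairs. The hardest part is to show that no other feature of the sample, including its uniformity, helps further.

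Several ingredients come from elsewhere. The two terms of \eqref{eq:gamma} are familiar as the geometric errors of surface finite elements; see Bonito, Demlow and Owen \cite{BDO} for eigenvalues. The rate $n^{-\beta/d-1/2}$ is Bakhvalov's rate for randomized integration \cite{Bakh}, and logarithm-free rates from independent samples appear in \cite{KNS}. Correcting a pilot by multilinear statistics is the method of \cite{BR,KP,RLTV}. Close pairs of design points determine the rate for variance estimation in regression \cite{SGWH}. The lower bound uses Nash's spirals \cite{Nash}.

\subsection{Statistical model}

For real $\beta>0$ let $\ell=\lceil\beta\rceil-1$. The $C^\beta$ norm controls the derivatives up to order $\ell$, and the H\"older seminorm of exponent $\beta-\ell$ of those of order $\ell$. Thus $\beta=2$ means $C^{1,1}$.

Let $\MM=\MM(d,D,\beta,L)$ be the class of compact connected $d$-dimensional submanifolds without boundary $\M\subset\bar B(0,L)\subset\R^D$ with the following property. For every $y\in\M$, inside the open ball $B(y,1/L)$ the set $\M$ coincides with the graph over $y+T_y\M$ of a map $f_y:T_y\M\to(T_y\M)^\perp$ with $\|f_y\|_{C^\beta}\le L$. This is essentially the class used in \cite{AL}. Write $\mu_\M$ for the normalized volume measure.

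We consider two minimax risks, with infima over all measurable functions of the sample.
\begin{itemize}
\item For samples with law $\mu_\M$,
\[
\mathcal R_n=\inf_{\hat\lambda}\sup_{\M\in\MM}\E|\hat\lambda-\lambda_j(\M)|.
\]
\item For samples with law $p\,\mu_\M$, where the probability density $p$ is unknown,
\[
\mathcal R_n'=\inf_{\hat\lambda}\sup_{\M\in\MM}\ \sup_{1/2\le p\le2}\E|\hat\lambda-\lambda_j(\M)|.
\]
\end{itemize}

\subsection{Main result}

\begin{assumption}\label{ass}
\begin{itemize}
\item[]
\item Manifold: $\M\in\MM(d,D,\beta,L)$, with $1\le d<D$ and $\beta\ge2$.
\item Sample points: they are independent with law $p\,\mu_\M$, where $1/2\le p\le2$.
\item Eigenvalue: $j\ge1$ is fixed, and eigenvalues are repeated according to multiplicity.
\end{itemize}
\end{assumption}

Put $s=\beta-1$, and
\begin{equation}\label{eq:rate}
\varepsilon_n=n^{-\frac\beta d-\frac12}+n^{-\frac{2s}d-\frac{2s}{4s+d_*}},\qquad
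d_*=\begin{cases}d-1,&d\le2,\\ d,&d\ge3.\end{cases}
\end{equation}

\begin{theorem}\label{thm:main}
Under Assumption \ref{ass}, there are constants $c,C>0$ depending only on $d,D,\beta,L,j$ such that $\mathcal R_n\le C\varepsilon_n$ for large $n$. If $D\ge4d+4$ and $L\ge L_0(d,\beta,j)$, then for large $n$
\[
c\,\varepsilon_n\le\mathcal R_n\le C\varepsilon_n .
\]
\end{theorem}

For $\beta=2$ the rate is $n^{-5/2}$ for curves, $n^{-7/5}$ for surfaces, and $n^{-2/d-2/(d+4)}$ for $d\ge3$. For large $\beta$ the first term of \eqref{eq:rate} dominates. The second theorem shows that some information on the sampling law is necessary to improve on the exponent $\beta/d$.

\begin{theorem}\label{thm:rough}
Under Assumption \ref{ass}, $\mathcal R_n'\le Cn^{-\beta/d}$ for large $n$. If $D\ge2d$ and $L\ge L_0(d,\beta,j)$, then $\mathcal R'_n=n^{-\beta/d+o(1)}$.
\end{theorem}

Sections 2 and 3 contain the proofs. Section 4 discusses what remains open.

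\section{Proof of the main theorems (Theorems \ref{thm:main} and \ref{thm:rough})}

The upper bound has three parts. We construct a pilot manifold (Theorem \ref{thm:pilot}), expand the spectrum around it (Theorem \ref{thm:pert}), and estimate the terms of the expansion from fresh samples. The lower bounds come last, and the proof of the main one (Theorem \ref{thm:wrinkle}) is deferred to Section 3.

We use the following notation. Throughout, $n$ is large.
\begin{itemize}
\item $c,C$: positive constants depending only on $d,D,\beta,L,j$. $A\lessapprox B$ means $A\le C(\log n)^CB$.
\item $h=n^{-1/d}$, $u=n^{-1/(4s+d_*)}$, $b=hu$. Thus
\begin{equation}\label{eq:scales}
\varepsilon_n=h^\beta n^{-1/2}+b^{2s},\qquad n^{-1/2}u^{-d_*/2}=u^{2s},\qquad h/u\le n^{-c}.
\end{equation}
\item A quantity is \emph{negligible} if it is $O(n^{-c}b^{2s})$. Anything $\lessapprox h^{4s}$ is negligible.
\item $K$: a smooth function on $\R^d$ supported in $\{1/2\le|z|\le1\}$, with integral one and vanishing moments of orders $1,\dots,\lceil2\beta\rceil$. We put $K_r=r^{-d}K(\cdot/r)$.
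\item $S_r$: convolution with $K_r$ on a smooth closed manifold, through a fixed atlas and partition of unity. It satisfies $\|f-S_rf\|_{W^{l,\infty}}\le Cr^{a-l}\|f\|_{C^a}$ for $l<a\le\beta$.
\item $\|f\|_x$: the $C^\beta$ norm of $z\mapsto f(x+hz)$ on $\{|z|\le10\}$, in the charts of that atlas.
\end{itemize}

\subsection{The pilot manifold}

\begin{theorem}\label{thm:pilot}
Under Assumption \ref{ass}, there are a manifold $\N$ computed from $n$ sample points and an event $\mathcal E$ with $\PP(\mathcal E^c)\le C\exp(-c\log^2n)$ such that:
\begin{itemize}
\item[(a)] $\N=F(\M_0)$, where $\M_0$ belongs to a finite list of smooth closed manifolds that does not depend on $n$. The map $F$ is a smooth $C$-bi-Lipschitz embedding with $\|F\|_{C^{l+2}}\le C_lh^{-l}$ for all integers $l\ge0$. For each $n$, the pair $(\M_0,F)$ takes finitely many values.
\item[(b)] On $\mathcal E$, there is a diffeomorphism $F+e:\M_0\to\M$ such that $F(x)$ is the point of $\N$ nearest to $F(x)+e(x)$. Moreover, for some function $\Xi$,
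\begin{equation}\label{eq:e}
\|e\|_x\le Ch^\beta\,\Xi(x),\qquad 1\le\Xi\lessapprox1,\qquad \E\Big[1_{\mathcal E}\int_{\M_0}\Xi^4\Big]\le C.
\end{equation}
\end{itemize}
\end{theorem}

\begin{proof}
By Arzel\`a--Ascoli, $\MM$ is compact in the Hausdorff metric, and convergence in $\MM$ implies $C^1$ convergence of the local graphs. Each $\M\in\MM$ is $C^1$ diffeomorphic to a smooth manifold $\M_0$ \cite[Ch.~2]{Hirsch}. Extend the diffeomorphism to a neighborhood of $\M$ and approximate it in $C^1$ by a smooth map. This map restricts to a diffeomorphism on all nearby members of $\MM$, with inverses bounded in $C^\beta$. By compactness, every member of $\MM$ is the image of one of finitely many $\M_0$ under a $C$-bi-Lipschitz map of $C^\beta$ norm at most $C$.

Apply $S_h$ to these maps for a finite $h^\beta$-net of $\MM$. We obtain a finite family of manifolds as in (a). It lies in $\MM(d,D,\beta,C)$ and approximates each member of $\MM$ within $C_1h^\beta$. Let $\N$ be the first manifold of the family that passes within $C_1h^\beta$ of every sample point.

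Fix a small $c_0>0$. For $y\in\M$, let $\varrho(y)$ be the least $r\in\{h,2h,4h,\dots\}$ such that each point of $\M\cap B(y,r)$ is within $c_0r$ of the sample. A covering argument gives
\begin{equation}\label{eq:tail}
\PP(\varrho(y)>r)\le C\exp(-c(r/h)^d),\qquad r\le c.
\end{equation}
Let $\mathcal E$ be the event that the sample is $c_0h\log^2n$-dense in $\M$. It has the stated probability, and on it $\varrho\le2h\log^2n$.

Work on $\mathcal E$, fix $y$, and put $r=\varrho(y)$. At scale $r$ both manifolds are within $Cr^2$ of a tangent plane, and each point of $\M\cap B(y,r)$ is within $2c_0r$ of $\N$. So the two planes make an angle at most $Cc_0$. Hence, in a ball of fixed radius about $y$, $\N$ is the graph over $y+T_y\M$ of a map $f'$ with $\|f'\|_{C^\beta}\le C$.

The difference $f'-f_y$ is $O(h^\beta)$ at the projected sample points, which are $2c_0r$-dense in the disc of radius $r/2$. Its Taylor polynomial is therefore $O(r^\beta)$ at those points. If $c_0$ is small, equivalence of norms on polynomials gives the same bound on the whole disc. It follows that $|\nabla^l(f'-f_y)|\le Cr^{\beta-l}$ for $l<\beta$, on any fixed multiple of the disc.

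In particular, the nearest point projection $\M\to\N$ is a local diffeomorphism. It is injective, since two points with the same image lie in one small graph. It is onto, since $\N$ is connected. This defines $e$.

Finally, dilate by $1/h$ about $y$. On a ball of fixed radius, the dilated $\N$ and its tubular coordinates have all derivatives bounded, by (a). The dilated $\M$ differs from it by a displacement of $C^\beta$ norm at most $Ch^s(r/h)^\beta=o(1)$. By the inverse function theorem, it is a graph in the tubular coordinates with the same bound. This proves \eqref{eq:e} with $\Xi(x)=(\varrho(F(x)+e(x))/h)^\beta$, the moment bound coming from \eqref{eq:tail}.
\end{proof}

\subsection{Perturbation results for the spectrum}

Let $\hat g$ and $g$ be the metrics induced on $\M_0$ by $F$ and $F+e$. Since $e$ is normal to $\N$, the difference $\gamma=g-\hat g$ is given by \eqref{eq:gamma}. As $2s\ge\beta$, we have $|\gamma|\le Ch^\beta\Xi^2$. Let $\hat\mu$ be the normalized volume of $\hat g$.

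An eigenvalue is not a smooth function of the metric at a crossing. We therefore work with matrices.

\begin{theorem}\label{thm:pert}
There are an integer $k$ with $j\le k\le C$, and symmetric matrix functions $\mathsf H_0,\mathsf H_1$ determined by $\N$, with the following properties for all $\|\gamma\|_\infty\le c$. We have $\mathsf H_0(\hat g)=I$, and the eigenvalues of $\mathsf H_1(\hat g+\gamma)$ relative to $\mathsf H_0(\hat g+\gamma)$ are $\lambda_0,\dots,\lambda_k$ of the metric $\hat g+\gamma$. Every entry $\Psi$ of these matrices has an expansion in symmetric multilinear forms,
\[
\Psi(\hat g+\gamma)=\Psi(\hat g)+\sum_{l\ge1}\Psi_l(\gamma,\dots,\gamma),\qquad|\Psi_l(\gamma,\dots,\gamma)|\le(C\|\gamma\|_\infty)^l .
\]
Here $\Psi_1(\gamma)=\int T^{ab}\gamma_{ab}\dd\hat\mu$ with $|\nabla^iT|\le C_ih^{-i}$ for all $i\ge0$. For $l=2,3$,
\begin{equation}\label{eq:holder}
|\Psi_l(\gamma_1,\dots,\gamma_l)|\le C\prod_i\|\gamma_i\|_{L^{p_i}}\qquad\text{if }\sum_i1/p_i=1,\quad p_i\le4 .
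\end{equation}
\end{theorem}

\begin{proof}
Since $\hat g$ is comparable to one of finitely many fixed metrics, there is $k\in[j,C]$ with $\lambda_{k+1}(\hat g)-\lambda_k(\hat g)\ge c$. Take a bounded contour around $\lambda_0(\hat g),\dots,\lambda_k(\hat g)$ at distance at least $c$ from the spectrum. Let $\phi_0,\dots,\phi_k$ be corresponding orthonormal eigenfunctions.

Let $\mathsf A_g,\mathsf B_g:W^{1,2}\to W^{-1,2}$ be the Dirichlet form and the $L^2$ form of $g$, and set
\[
\mathsf H_\iota(g)_{ii'}=\frac1{2\pi\ii}\oint z^\iota\big\langle\mathsf B_g\phi_i,(z\mathsf B_g-\mathsf A_g)^{-1}\mathsf B_g\phi_{i'}\big\rangle\dd z,\qquad\iota=0,1.
\]
These are the matrices of $\mathsf B_g$ and $\mathsf A_g$ on the Riesz projections of the $\phi_i$. Those projections form a basis of the span of the first $k+1$ eigenfunctions of $g$, which proves the first claim.

The metric $\hat g$ is uniformly Lipschitz. By the Schauder and $L^p$ estimates \cite[Chs.~5, 7]{GM}, the $\phi_i$ are bounded in $W^{1,\infty}$, and on the contour $R=(z\mathsf B_{\hat g}-\mathsf A_{\hat g})^{-1}$ is bounded from $W^{-1,p}$ to $W^{1,p}$ for $4/3\le p\le4$. Interior estimates at scale $h$ give $|\nabla^{l+1}\phi_i|\le C_lh^{-l}$.

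The coefficients of $\mathsf A_g,\mathsf B_g$ at $x$ are analytic functions of $\gamma(x)$. Expand them and the resolvent in power series. Since $R\mathsf B_{\hat g}\phi_i=\phi_i/(z-\lambda_i(\hat g))$, each nonconstant term is a bounded scalar times
\[
\langle\phi_i,\Gamma_1R\,\Gamma_2\cdots R\,\Gamma_{l'}\phi_{i'}\rangle .
\]
Each $\Gamma$ is a bilinear form in functions and their gradients, with coefficients that are homogeneous polynomials in $\gamma(x)$. The bound with $p=2$ gives convergence of the series. The terms of degree one contain no $R$, which gives the form of $\Psi_1$. H\"older's inequality gives \eqref{eq:holder}, because every nonempty proper partial sum of the $1/p_i$ lies in $[1/4,3/4]$.
\end{proof}

By the min--max principle, the eigenvalues are Lipschitz functions of the two matrices. Hence on $\mathcal E$
\[
|\lambda_j(\N)-\lambda_j(\M)|\le C\|\gamma\|_{L^1}+C\|\gamma\|_\infty^2\le Ch^\beta\int\Xi^2 .
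\]
Both eigenvalues are always bounded, so this proves the upper bound in Theorem \ref{thm:rough}.

Now let the sampling be uniform. Projecting a fresh sample point onto $\N$ reveals a pair $(x,e(x))$, where $x$ has law $q\hat\mu$ and $q\propto\det(I+\hat g^{-1}\gamma)^{1/2}$. The density $q$ is unknown. We expand it as $q=1+q_1+q_2+\cdots$ by degree in $(e,\nabla e)$. Here $q_1$ is $-e\cdot\operatorname{tr}\II$ minus its mean, and
\[
|q-1|\lessapprox h^\beta,\qquad|q-1-q_1|\lessapprox h^{2s},\qquad\|1+q_1\|_x\le C.
\]
The next statement rewrites the expansion in terms of quantities the sample can measure.

\begin{proposition}\label{prop:dec}
Let $m=eq$. On $\mathcal E$, up to a negligible error,
\begin{equation}\label{eq:dec}
\Psi(g)=\Psi(\hat g)+A_1(m)+G+A_2(m,m)+A_3(e,e,e),
\end{equation}
where
\[
A_1(f)=-2\int T^{ab}\,\II_{ab}\cdot f\dd\hat\mu,\qquad G=\int T^{ab}\,\p_ae\cdot\p_be\,(1+q_1)^2\dd\hat\mu .
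\]
The symmetric forms $A_2,A_3$ act on $\R^D$-valued functions, are determined by $\N$, and satisfy
\[
|A_2(f_1,f_2)|\le C\|f_1\|_{L^2}\|f_2\|_{L^2},\quad|A_3(f_1,f_2,f_3)|\le C\|f_1\|_{W^{1,4}}\|f_2\|_{W^{1,4}}\|f_3\|_{W^{1,2}} .
\]
\end{proposition}

\begin{proof}
Let $\gamma'$ and $\gamma''$ be the linear and quadratic terms of \eqref{eq:gamma}. Define the forms by polarizing
\begin{align*}
A_2(e,e)&=\Psi_2(\gamma',\gamma')-A_1(eq_1),\\
A_3(e,e,e)&=2\Psi_2(\gamma',\gamma'')+\Psi_3(\gamma',\gamma',\gamma')-A_1(eq_2)-2\Psi_1(q_1\gamma'')-2A_2(e,eq_1).
\end{align*}
The two sides of \eqref{eq:dec} then agree up to degree three in $(e,\nabla e)$. The remainder is at most $C\|e\|_{W^{1,\infty}}^4\lessapprox h^{4s}$. The bounds follow from \eqref{eq:holder} and H\"older's inequality, since $\gamma'$ and $q_1$ contain no derivative of $e$.
\end{proof}

\subsection{Estimation of the correction terms}

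We may assume that there are four independent samples of size $n$, as this only changes constants. The first produces $\N$. We condition on it and assume $\mathcal E$. The term $A_1(m)$ is estimated without bias by a sample mean, with standard deviation at most
\begin{equation}\label{eq:lin}
Cn^{-1/2}\|e\|_{L^2}\le Ch^\beta n^{-1/2}\int\Xi^4 .
\end{equation}

\begin{lemma}\label{lem:higher}
$A_2(m,m)$ and $A_3(e,e,e)$ can be estimated with negligible expected error.
\end{lemma}

\begin{proof}
The two terms are $\lessapprox h^{2s+2}$ and $\lessapprox h^{3s}$. If $d\le2$ they are negligible, and we estimate them by zero.

Let $d\ge3$. From the three fresh samples form $m_i=\frac1n\sum_xe(x)\delta_x$, $i=1,2,3$, viewed as generalized densities with respect to $\hat\mu$. They are independent with mean $m$, and
\begin{equation}\label{eq:cov}
\operatorname{Var}\langle m_i,f\rangle\lessapprox h^{2\beta}n^{-1}\|f\|_{L^2}^2 .
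\end{equation}

For the quadratic term use $A_2(S_bm_1,(2-S_b)m_2)$. This is well defined, because $A_2(f,\cdot)$ is represented by a smooth function when $f$ is smooth. The bias is $-A_2(m-S_bm,m-S_bm)$. At scale $h$, the $C^s$ norm of $m$ is $\lessapprox h^\beta$. So the bias is $\lessapprox(h^\beta u^s)^2=h^2b^{2s}$. By \eqref{eq:cov}, $\E\|S_bm_1\|_{L^2}^2\lessapprox h^{2\beta}u^{-d}$, and the standard deviation is $\lessapprox h^{2\beta}n^{-1/2}u^{-d/2}=h^2b^{2s}$.

For the cubic term put $v=u^{d/(2d+4)}$ and $S'=S_{hv}$, and use
\[
A_3\big(S'm_1,\,S'm_2,\,(3S_b-2S')m_3\big).
\]
We transform its mean in three steps.
\begin{itemize}
\item Replace $m$ by $e$. This costs $\lessapprox h^{4s}$, since $\|m-e\|_\infty/b\lessapprox h^{2s}$.
\item Replace $S_be$ by $e$. This costs $\lessapprox h^{2s}b^s=b^{2s}(h/u)^s$.
\item The result differs from $A_3(e,e,e)$ by terms with at least two factors $e-S'e$. These are $\lessapprox h^s(hv)^{2s}=b^{2s}(hv^2/u^2)^s$, and $hv^2/u^2=u^{4s/d-2/(d+2)}\le n^{-c}$.
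\end{itemize}
So the bias is negligible.

For the variance, telescope into three terms, in each of which one argument is centered. Apply \eqref{eq:cov} to that argument. What remains is the expected squared $W^{-1,2}$ norm of a bilinear expression in two independent smooth fields. This depends only on their means and covariances, so we may take the fields to be Gaussian. By \eqref{eq:cov} at each point, the Gaussian version of $S'm_i$ has $W^{1,4}$ norm $\lessapprox h^\beta(hv)^{-1}v^{-d/2}$ in mean square. The bound on $A_3$ now gives a standard deviation
\[
\lessapprox h^{3\beta}n^{-1/2}b^{-1}(hv)^{-2}v^{-d}=h^{3s}u^{-1}n^{-1/2}u^{-d/2}=b^{2s}h^s/u,
\]
which is negligible.
\end{proof}

It remains to estimate $G$. By a partition of unity we work in one chart, where $\dd\hat\mu=\hat p\dd x$. We absorb $\hat p$ and the cutoff into $T$. For $r\le h$ and a weight $\omega$, let
\[
\mathcal K_r(x,y)=\tfrac12T^{ab}(x)(\p_a\p_bK_r)(y-x),
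\]
\[
I_r[\omega]=\iint\mathcal K_r(x,y)|e(x)-e(y)|^2\omega(x)\omega(y)\dd x\dd y .
\]

\begin{lemma}\label{lem:bias}
$|I_r[1+q_1]-G|\le Cr^{2s}\int\Xi^4$.
\end{lemma}

\begin{proof}
Put $\omega=1+q_1$ and
\[
\Phi^{ab}(z)=\int T^{ab}(x)\omega(x)\omega(x+z)|e(x+z)-e(x)|^2\dd x .
\]
We cut off $\omega$ away from the support of $T$, which does not affect small $z$. Then $\Phi^{ab}$ is a sum of correlations $\int f_1(x)f_2(x+z)\dd x$, where $\|f_i\|_x\le C(h^\beta\Xi(x))^{a_i}$ and $a_1+a_2=2$.

Apply Plancherel's theorem to finite differences of $f_i$ of order $\lceil\beta\rceil$. It shows that the $L^2$ norm of $\hat f_i$ on $\{\Lambda\le|\xi|\le2\Lambda\}$ is at most $C(h\Lambda)^{-\beta}\|(h^\beta\Xi)^{a_i}\|_{L^2}$; for $h\Lambda\le1$ this is trivial. Hence the $L^1$ norm of $\hat\Phi^{ab}$ on that shell is at most $C\Lambda^{-2\beta}\int\Xi^4$.

In particular $\Phi^{ab}$ is twice continuously differentiable. We have $G=\frac12\p_a\p_b\Phi^{ab}(0)$ and $I_r[\omega]=\frac12\int K_r\,\p_a\p_b\Phi^{ab}$. By the moment conditions on $K$, the difference is at most
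\[
C\sum_{\Lambda\in2^{\mathbb Z}}\min\{1,(r\Lambda)^{2\beta}\}\Lambda^{-2s}\int\Xi^4\le Cr^{2s}\int\Xi^4 .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:grad}
$G$ can be estimated with expected error at most $Cb^{2s}\int\Xi^4$.
\end{lemma}

\begin{proof}
Let $\Upsilon$ be a known function of $l\le3$ points and of the values of $e$ there. Average $\Upsilon/\prod\hat p(x_i)$ over all tuples with one point from each of $l$ fresh samples. The mean is $\int\Upsilon\prod q(x_i)\dd x_i$. By the Hoeffding decomposition the variance is at most
\begin{equation}\label{eq:hoeff}
C\sum_{\emptyset\ne I\subset\{1,\dots,l\}}n^{-|I|}\Big\|\int|\Upsilon|\dd x_{I^c}\Big\|_{L^2}^2 .
\end{equation}
Below we omit the factors $\Xi$. They contribute at most $\int\Xi^4$ to each variance.

The function $\mathcal K_r(x,y)|e(x)-e(y)|^2$ is $O(r^{-d}h^{2s})$ and vanishes for $|x-y|>r$. So we can estimate $I_r[q]$ without bias, with standard deviation at most
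\begin{equation}\label{eq:pair}
Ch^{2s}n^{-1/2}(r/h)^{-d/2}.
\end{equation}
Also $|I_r[q]-I_r[1+q_1]|\lessapprox h^{4s}$. For $d\ge3$, take $r=b$ and use \eqref{eq:scales} and Lemma \ref{lem:bias}.

Let $d\le2$. Replacing the weights $q$ or $1+q_1$ by one in any of the integrals below costs $\lessapprox h^{2s+\beta}$, which is negligible. We make this replacement and write $I_r=I_r[1]$. For any three points and $0<\tau<1$,
\begin{multline}\label{eq:triple}
\frac{|e(w)-e(x)|^2}\tau+\frac{|e(y)-e(w)|^2}{1-\tau}-|e(y)-e(x)|^2\\
=\frac{|e(w)-(1-\tau)e(x)-\tau e(y)|^2}{\tau(1-\tau)} .
\end{multline}
Put $v=r/h$ and $w=x+\tau(y-x)+\theta(y-x)^\perp$. Here $(\tau,\theta)$ is uniform on $[\frac13,\frac23]\times[-v,v]$, and $\perp$ is rotation by a right angle. If $d=1$ there is no $\theta$. By \eqref{eq:e}, the right side of \eqref{eq:triple} is $O(r^2v^2h^{2s})$.

Integrate \eqref{eq:triple} against $\mathcal K_r(x,y)$. In the first two terms, change variables to $(x,w)$ and $(w,y)$. The kernels become $\tau\mathcal K_{\tau r}$ and $(1-\tau)\mathcal K_{(1-\tau)r}$, up to known errors $O(vr^{-d-2})$, because $|\theta|\le v$ and $|\nabla T|\le C/h$. Averaging in $(\tau,\theta)$, we find
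\begin{align*}
\mathcal D(r)&:=\E_\tau\big[\tau I_{\tau r}+(1-\tau)I_{(1-\tau)r}\big]-I_r\\
&=\iiint\Upsilon_r(x,y,w)\dd x\dd y\dd w+\iint\mathcal K'_r(x,y)|e(x)-e(y)|^2\dd x\dd y .
\end{align*}
The kernel $\mathcal K_r'$ is $O(vr^{-d-2})$ and vanishes for $|x-y|>2r$. The function $\Upsilon_r$ is the product of $\mathcal K_r$, the right side of \eqref{eq:triple}, and the density of $w$. Thus $|\Upsilon_r|\le Ch^{2s}r^{-2d}v^{3-d}$. On its support the three points are within $2r$ of each other, and given any two of them the third lies in a set of measure $Cr^dv^{d-1}$.

By \eqref{eq:hoeff}, $\mathcal D(r)$ has an estimator with variance at most $Ch^{4s}n^{-1}(v^{5-3d}+v^{2-d})$. Its standard deviation is thus at most $Ch^{2s}n^{-1/2}v^{1/2}$ for $d=1$, and $Ch^{2s}n^{-1/2}v^{-1/2}$ for $d=2$.

Let $\tau_1,\tau_2,\dots$ be independent with density $6\tau$ on $[\frac13,\frac23]$, so that $\mathcal D(r)=\E I_{\tau_1r}-I_r$. Put $r_l=h\tau_1\cdots\tau_l$, and let $l_*$ be the first index with $r_l\le b$. Then
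\[
\E I_{r_{l_*}}=I_h+\E\sum_{l<l_*}\mathcal D(r_l),
\]
with expectations over the $\tau_l$ only. The left side is within $Cb^{2s}\int\Xi^4$ of $G$. Estimate the right side term by term, using \eqref{eq:pair} for $I_h$. The $r_l$ decrease geometrically, so the total standard deviation is at most $Ch^{2s}n^{-1/2}u^{-d_*/2}=Cb^{2s}$.
\end{proof}

By Proposition \ref{prop:dec}, \eqref{eq:lin}, and Lemmas \ref{lem:higher} and \ref{lem:grad}, we have symmetric estimates of $\mathsf H_0(g)$ and $\mathsf H_1(g)$ with conditional expected error at most $C\varepsilon_n\int\Xi^4$. Let $\hat\lambda$ be their relative eigenvalue of index $j$, truncated to $[0,\sup_\MM\lambda_j]$. Put $\hat\lambda=0$ if a projection onto $\N$ is undefined, or if the estimate of $\mathsf H_0$ is not within $1/2$ of $I$. On $\mathcal E$, the error of $\hat\lambda$ is at most $C$ times the error of the matrices. Now \eqref{eq:e} gives $\mathcal R_n\le C\varepsilon_n$.

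\subsection{Lower bounds}

All our examples are perturbations of the flat torus
\[
\T=(\R/(j+1)\mathbb Z)\times(\R/\mathbb Z)^{d-1},
\]
embedded isometrically in $\R^{2d}$ by a map $F_0$ as a product of circles. The perturbations are bounded in $C^\beta$ and tend to zero in $C^1$, so the manifolds belong to $\MM$ when $L\ge L_0$.

The eigenvalue $\lambda=\lambda_j(\T)$ is double. Its normalized eigenfunctions are $(2/|\T|)^{1/2}\cos(\sqrt\lambda\,x^1+\theta)$. Let $\phi_1,\phi_2$ be an orthonormal pair of them. By first-order perturbation theory \cite[Ch.~VII]{Kato}, $\lambda_j(I+\gamma)-\lambda$ is within $C\|\gamma\|_\infty^2$ of an eigenvalue of the matrix
\begin{equation}\label{eq:first}
\int_\T\Big(-\gamma(\nabla\phi_a,\nabla\phi_b)+\tfrac12\operatorname{tr}\gamma\,(\nabla\phi_a\cdot\nabla\phi_b-\lambda\phi_a\phi_b)\Big)\dd x .
\end{equation}

We use two standard reductions. First, we may observe a Poisson process whose intensity is a multiple of the sampling law, with total mass at least $2n$. With probability $1-o(1)$ it supplies $n$ independent samples. Second, suppose two priors give laws of the data at total variation distance at most $1/2$. Suppose also that under them $\lambda_j$ lies, with probability $1-o(1)$, within $\delta/4$ of two numbers that are $\delta$ apart. Then the minimax risk is at least $c\delta$ \cite[Section 2.7.4]{Tsy}.

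Fix a smooth $\chi\ge0$, not identically zero, with compact support in $(-\frac12,\frac12)^d$.

\begin{lemma}\label{lem:mono}
Divide $\T$ into cubes $Q$ of small dyadic side $r$. There are manifolds $\M_\sigma\in\MM$, parametrized by $\T$ and indexed by signs $\sigma_Q=\pm1$, with the following properties. The part over $Q$ depends only on $\sigma_Q$, and the volume element is $1+o(1)$ as $r\to0$. Changing one sign from $+1$ to $-1$ increases $\lambda_j$ by an amount between $cr^{\beta+d}$ and $Cr^{\beta+d}$.
\end{lemma}

\begin{proof}
Replace the radius $R$ of the first circle by $R+f_\sigma$, where $f_\sigma=r^\beta\sum_Q\sigma_Q\chi((x-z_Q)/r)$ and $z_Q$ is the center of $Q$. The metric is $g_*+(2f_\sigma/R)(\mathrm dx^1)^2$, with $g_*$ independent of the signs. Use this formula for all $\sigma_Q\in[-1,1]$.

These metrics tend to $I$ in the Lipschitz norm, uniformly in $\sigma$. So every normalized eigenfunction for $\lambda_j$ is $o(1)$-close in $C^1$ to a normalized eigenfunction $\phi$ of $\T$ for $\lambda$. By Rellich's theorem \cite{Kato}, $\lambda_j$ is continuous and piecewise analytic in $\sigma_Q$, and its derivative is the first variation at some eigenfunction. This derivative equals
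\[
-\int\Big(\tfrac12(\p_1\phi)^2+\tfrac12\lambda\phi^2+o(1)\Big)\frac{\p g_{11}}{\p\sigma_Q}\dd x=-\Big(\frac\lambda{|\T|}+o(1)\Big)\frac{2r^{\beta+d}}R\int\chi .\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:linear}
If $D\ge2d$ and $L\ge L_0$, then $\mathcal R_n\ge cn^{-\beta/d-1/2}$. Moreover, for every $\tau>0$, we have $\mathcal R_n'\ge c_\tau n^{-(1+\tau)\beta/d}$ for large $n$.
\end{theorem}

\begin{proof}
For the first bound take the largest dyadic $r$ with $2nr^d\le1$, and intensity $2n$ times the volume measure. Choose the signs independently, with probabilities proportional to $\exp(2n\operatorname{vol}(\text{part over }Q))$. With probability $1-o(1)$ there are $N\ge cn$ cubes without sample points. Given the data and all other signs, their signs are independent and uniform.

Consider the choices of these signs for which $\lambda_j$ lies in a given interval of length $c_2r^{\beta+d}\sqrt N$. By Lemma \ref{lem:mono}, they contain no chain longer than $1+Cc_2\sqrt N$ in the Boolean lattice, so they form a union of that many antichains. By Sperner's theorem each antichain has probability at most $C/\sqrt N$; this is the argument of Erd\H os \cite{Erdos}. For small $c_2$ the total is at most $1/2$. So every estimator errs by $cr^{\beta+d}\sqrt n$ with probability at least $1/2-o(1)$.

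For the second bound take $r\asymp n^{-(1+\tau)/d}$, $\nu=2nr^d$, and an integer $k>1/\tau$. By linear independence of monomials, there is a function $a$ on $[1,\frac32]$ with $|a|\le1$, $\int a>0$, and $\int a(t)t^l\dd t=0$ for $1\le l\le k$. Define two priors by drawing the pairs $(\sigma_Q,t_Q)$ independently with law proportional to
\[
\exp(\nu t)\,(1\pm\sigma a(t))\dd t .
\]
Use the intensity $2nt_Q\dd x$ over $Q$. The corresponding sampling density lies in $[\frac12,2]$.

The data over $Q$ are generated from the number $l$ of points and, if $l\ge1$, the sign $\sigma_Q$. For $l\le k$ these outcomes have the same probabilities under both priors. Some cube has more than $k$ points with probability $O(n\nu^k)=o(1)$. So the total variation distance is $o(1)$.

On the other hand, $\E\sigma_Q=\pm(2\int a+o(1))$. By a monotone coupling and Lemma \ref{lem:mono}, the two means of $\lambda_j$ differ by at least $c_\tau r^\beta$. By the Efron--Stein inequality the standard deviations are $O(r^{\beta+d/2})$. The second reduction applies.
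\end{proof}

This completes the proof of Theorem \ref{thm:rough}. Theorem \ref{thm:main} follows from one more bound.

\begin{theorem}\label{thm:wrinkle}
Let $D\ge4d+4$ and $L\ge L_0$. If the second term of \eqref{eq:rate} is strictly larger than the first, then $\mathcal R_n\ge cb^{2s}$.
\end{theorem}

\section{Proof of Theorem \ref{thm:wrinkle}}

The hypothesis says that $\frac{s-1}d-\frac{d_*}{2(4s+d_*)}<0$, which excludes $d=1$. The left side increases with $s$. When $4s+d_*=3d$ it equals $(9d-5d_*-12)/(12d)$, which is nonnegative for $d\ge2$. So we can fix $\kappa>0$ with
\begin{equation}\label{eq:kappa}
4s+d_*+4\kappa<3d .
\end{equation}
Let $\nu_0\le1$ be a small constant. In this section $h$ is the largest power of two with $\nu:=2nh^d\le\nu_0$, and $u$ is the largest power of two with $u^{4s+d_*}\le h^d$. We keep $b=hu$, which changes only by a constant factor. The constants in the three lemmas below do not depend on $\nu_0$.

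We wrinkle the torus at scale $b$, in direction $\iota=1$ or $\iota=2$. A single sample point will carry no information on $\iota$. To hide $\iota$ from close pairs and triples, we add a random mask at all scales between $b$ and $h$.

Divide $\T$ into \emph{blocks} of side $h$. The \emph{core} of a block is the concentric closed cube of side $h/2$. Divide each core into \emph{cells} of side $b$. On the cell with center $z$, define the complex-valued wrinkle
\[
w(x)=b^\beta\chi\Big(\frac{x-z}b\Big)\exp\Big(\ii\Theta_z+\ii\sigma_z\frac{x^\iota-z^\iota}b\Big),
\]
where $\Theta_z$ is a uniform angle and $\sigma_z$ a uniform sign. Outside the cores $w=0$. The mask is
\[
f_\xi(x)=\sum_r\sum_zr^\beta(r/h)^\kappa\,(\zeta P_{r,z})\Big(\frac{x-z}r\Big).
\]
Here $r$ runs over the powers of two in $[b,c_1h]$, with $c_1=1/(20\sqrt d)$, and $z$ runs over the points of $r\mathbb Z^d$ in the cores. The smooth cutoff $\zeta$ is one on $B(0,2\sqrt d)$ and is supported in $B(0,4\sqrt d)$. Each $P_{r,z}$ is a complex polynomial of degree at most two. The vector $\xi$ lists the real and imaginary parts of all their coefficients. Its entries have density $\eta^4$, where $\eta\ge0$ is smooth and supported in $[-1,1]$. All these variables are independent, and we call their joint law the \emph{base law}.

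Put $f=f_\xi+w$. Each summand is supported in one block, $\|f\|_{C^\beta}\le C$, and
\begin{equation}\label{eq:f}
|\nabla^{l+1}f|\le C_lh^sb^{-l},\qquad l\ge0 .
\end{equation}

Uniform samples are sensitive to the volume element. In high dimension even an error of size $h^{4s}$ exceeds $n^{-1/2}$ and cannot be ignored. The next lemma removes this error using extra coordinates that reveal almost nothing. Its proof is in the Appendix.

\begin{lemma}\label{lem:vol}
There are $d+1$ grids of cubes of side $h^2$, functions $a_0,\dots,a_d\ge0$, and an $h$-periodic function $Z$ with $1\le Z\le1+Ch^{4s}$, all independent of $f$, with the following property. For each $f$ satisfying \eqref{eq:f}, there are real functions $\varphi_U$ on the cubes $U$ of these grids such that, for arbitrary angles $\Theta_U$:
\begin{itemize}
\item the function $w_l$, equal to $a_l\exp(\ii\Theta_U+\ii\varphi_U)$ on each cube $U$ of grid $l$, satisfies $\|w_l\|_{C^\beta}\le C$ and $|\nabla w_l|\le Ch^{2s}$;
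\item the embedding $(F_0,f,w_0,\dots,w_d):\T\to\R^{4d+4}$ has volume element exactly
\[
J=Z\,\big(1+\tfrac12|\nabla f|^2\big).
\]
\end{itemize}
\end{lemma}

We take this embedding with independent uniform $\Theta_U$, and observe the Poisson process of intensity $2nJ\dd x$ on its image. Prior $\iota$ is the base law reweighted by $\exp(2n\int_\T J)$. The blocks remain independent under it. In each block its density with respect to the base law is $1+O(h^{2s})$.

\begin{lemma}\label{lem:sep}
There are numbers $\lambda^{(1)},\lambda^{(2)}$ with $|\lambda^{(1)}-\lambda^{(2)}|\ge cb^{2s}$ such that $\lambda_j=\lambda^{(\iota)}+o(b^{2s})$ in probability under prior $\iota$.
\end{lemma}

\begin{proof}
The metric is $I+\gamma+O(h^{4s})$, where $\gamma=\operatorname{Re}(\nabla f\otimes\overline{\nabla f})=O(h^{2s})$. Since $h^{4s}=o(b^{2s})$, it suffices to study the matrix \eqref{eq:first}. It is a sum of independent contributions from the blocks, so its standard deviation is $O(h^{2s+d/2})$. This is $o(b^{2s})$ because $d_*\ge1$.

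The integrand is $-\lambda\gamma_{11}\delta_{ab}/|\T|$ plus terms with a factor $\cos(2\sqrt\lambda\,x^1)$ or $\sin(2\sqrt\lambda\,x^1)$. The latter do not contribute to the mean, because $\E\gamma$ is $h$-periodic. Under the base law, the values of $\E\gamma_{11}$ for $\iota=1$ and $\iota=2$ differ by $b^{2s}\chi^2((x-z)/b)$ on each cell, and agree elsewhere. The reweighting changes them by $O(h^{4s})$.
\end{proof}

For finite measures write $d_H^2(P,P')=\int(\sqrt{\mathrm dP}-\sqrt{\mathrm dP'})^2$. This is jointly convex and does not increase under measurable maps.

\begin{lemma}\label{lem:hell}
Let $P_\iota$ be the law under prior $\iota$ of the pairs $(x_i,f(x_i))$ observed in one block. Then $d_H^2(P_1,P_2)\le C\nu^2u^{4s+d_*}$.
\end{lemma}

\begin{proof}
For positions $\mathbf x=(x_1,\dots,x_N)$ in the block, define a measure on $\mathbb C^N$ by
\[
\Lambda_{\iota,\mathbf x}(A)=\E_{\rm base}\Big[1_A\big(f(x_1),\dots,f(x_N)\big)\prod_iJ(x_i)\Big].
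\]
Let $\E_{\mathbf x}$ be the expectation over a homogeneous Poisson process of intensity $2n$ in the block. The reweighting cancels the exponential factor of the Poisson likelihood. So $P_\iota$ is the normalization of the measure obtained by drawing $\mathbf x$ from this process and the values from $\Lambda_{\iota,\mathbf x}$. That measure has mass at least one, hence
\begin{equation}\label{eq:h1}
d_H^2(P_1,P_2)\le4\,\E_{\mathbf x}\,d_H^2(\Lambda_{1,\mathbf x},\Lambda_{2,\mathbf x}).
\end{equation}

\emph{Step 1: single points.} Call a cell \emph{crowded} if it contains at least two of the points. Write $w=w^0+w^1$, where $w^1$ is the part of $w$ in crowded cells. Let $\Lambda_{0,\mathbf x}$ be the measure defined with $w^0$ in place of $w$, in both $f$ and $J$.

This measure does not depend on $\iota$. Indeed, if $x$ is alone in its cell, the phase $\theta$ of $w(x)$ is uniform and independent of $\sigma_z$. The value $f(x)$ depends only on $\xi$ and $\theta$. Given these, the average of $|\nabla f(x)|^2$ over $\sigma_z$ is
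\[
|\nabla f_\xi(x)+b^s\exp(\ii\theta)\nabla\chi|^2+b^{2s}\chi^2,
\]
with $\chi$ and $\nabla\chi$ evaluated at $(x-z)/b$. This is the same for both directions.

\emph{Step 2: moving the mask.} Suppose a cell is crowded. Fix the wrinkles, and suppose that a coefficient vector $\Delta$ satisfies $f_\Delta(x_i)=w^1(x_i)$ for all $i$. Let $|\Delta|$ be its $\ell^1$ norm, and assume $|\Delta|\le1$.

Let $\rho$ be the density of $\xi$. Let $W_\tau(\xi)$ be $\prod_iJ(x_i)$ computed for $f_\xi+w^0+\tau w^1$, and put
\[
\psi_\tau(\xi)=\big(W_\tau(\xi-\tau\Delta)\,\rho(\xi-\tau\Delta)\big)^{1/4},\qquad|\tau|\le1 .
\]
The weighted law of the values of $f_\xi+w^0+\tau w^1$ is the image of $\psi_\tau^4\dd\xi$ under the map $\xi\mapsto((f_\xi+w^0)(x_i))_i$, which does not depend on $\tau$. Since $\rho^{1/4}$ is a product of copies of $\eta$, and $|\nabla w^1-\nabla f_\Delta|\le C(u^s+|\Delta|)$, we have
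\[
\|\p_\tau^l\psi_\tau\|_{L^4}\le C^N(u^s+|\Delta|)^l,\qquad l=0,1,2.
\]

The base law is invariant under $w^1\mapsto-w^1$, so we may average over $\tau=\pm1$. This cancels the first order. Precisely,
\[
\Big|\Big(\frac{\psi_1^4+\psi_{-1}^4}2\Big)^{1/2}-\psi_0^2\Big|\le(\psi_1-\psi_{-1})^2+\Big|\frac{\psi_1^2+\psi_{-1}^2}2-\psi_0^2\Big|,
\]
and the right side has $L^2$ norm at most $C^N(u^s+|\Delta|)^2$.

Let $\delta(\mathbf x)\in[0,\infty]$ be the supremum, over the wrinkles, of the least possible $|\Delta|$. All the measures involved have mass at most $2^N$. By convexity and the triangle inequality through $\Lambda_{0,\mathbf x}$,
\begin{equation}\label{eq:h2}
d_H^2(\Lambda_{1,\mathbf x},\Lambda_{2,\mathbf x})\le C^N\,1_{\{\text{a cell is crowded}\}}\min\{1,(u^s+\delta(\mathbf x))^4\}.
\end{equation}

\emph{Step 3: interpolation.} We build $\Delta$ as a sum over the crowded cells. Fix one, with wrinkle $w_*$ (extended by zero) and two of its points $x_1,x_2$. Among the other points of the block, let $x_3$ be the nearest to $x_1$, at distance $\varrho$. Let $\varrho'$ be the distance to the next one, with $\varrho'=\infty$ if there is none. Let $r$ be the largest power of two not exceeding $c_1\min\{\varrho',h\}$. If $r<b$, we use the bound one for the minimum in \eqref{eq:h2}.

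Otherwise, one of the cutoffs of the mask at scale $r$ equals one on the cell and vanishes at every point other than $x_1,x_2,x_3$. So it suffices to find a polynomial $P$ of degree at most two that agrees with $w_*$ at these three points. Let $\|P\|$ be its maximum on $B(x_1,r)$.

Let $P_0$ be the affine interpolant at $x_1,x_2$ with least gradient, so that $|\nabla P_0|\le Cb^s$ and $\|P_0\|\le Cb^sr$. If $x_3$ does not exist, take $P=P_0$. If it does, then $\varrho\le Cr$ and
\[
|w_*(x_3)-P_0(x_3)|\le Cb^s\min_{i=1,2}|x_3-x_i| .
\]
Let $\alpha\varrho$ be the distance from $x_3$ to the line through $x_1,x_2$. There are three choices.
\begin{itemize}
\item Add to $P_0$ an affine function vanishing on that line. Then $\|P\|\le Cb^sr/\alpha$.
\item Add to $P_0$ a multiple of $\prod_{i=1,2}(x-x_i)\cdot(x_3-x_i)$. Then $\|P\|\le Cb^sr^2/\varrho$.
\item Use the Kergin interpolant \cite{Kergin},
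\[
P(x)=w_*(x_1)+\int_{[x_1,x_2]}\nabla w_*\cdot(x-x_1)+\int_{[x_1,x_2,x_3]}\nabla^2w_*(x-x_1,x-x_2),
\]
where the two simplices carry uniform measures of mass $1$ and $1/2$. Since $|\nabla^2w_*|\le Cb^{s-1}$, we get $\|P\|\le Cb^sr^2/b$.
\end{itemize}
With the best choice, the cell contributes to $|\Delta|$ at most\begin{equation}\label{eq:cost}
C\,(b/r)^s(h/r)^\kappa\Big(\alpha+\frac{\varrho+b}r\Big)^{-1},
\end{equation}
where the last factor is omitted if $x_3$ does not exist.

\emph{Step 4: averaging over the positions.} In polar coordinates about $x_1$,
\begin{multline}\label{eq:int}
\int_{\varrho\le Cr}\Big(\alpha+\frac{\varrho+b}r\Big)^{-4}\dd x_3\\
\le Cr^d\int_0^C\!\!\int_0^1\frac{t^{d-1}\alpha^{d-2}}{(\alpha+t+b/r)^4}\dd\alpha\dd t\le Cr^d(b/r)^{d_*-d}.
\end{multline}
Indeed, the double integral is bounded for $d\ge3$ and is $O(r/b)$ for $d=2$.

The minimum in \eqref{eq:h2} is at most $CN^3$ times the sum of the corresponding minima for the individual crowded cells. The resulting factor $C^N$ is absorbed by multiplying the Poisson intensity by $C$, at the cost of a factor $\exp(C\nu)$.

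Now apply the Mecke formula. The expected number of pairs in a common cell is at most $C\nu^2u^d$. Given such a pair, the case $r<b$ has probability $O(u^{2d})$. The largest value of $r$ contributes $O(u^{4s+d_*-d})$, by \eqref{eq:cost} and \eqref{eq:int}. Each smaller $r$ requires both $x_3$ and one more point within distance $Cr$ of $x_1$. So \eqref{eq:h1} is at most
\[
C\nu^2u^d\Big(u^{2d}+u^{4s+d_*-d}+\sum_r(r/h)^{2d-4\kappa}(b/r)^{4s+d_*-d}\Big).
\]
By \eqref{eq:kappa} the sum is dominated by the largest $r$, and the bracket is $O(u^{4s+d_*-d})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wrinkle}]
There are $Ch^{-d}$ independent blocks. By Lemma \ref{lem:hell} and the choice of $u$, the two laws of all the pairs $(x_i,f(x_i))$ are within $C\nu$ in total variation.

The full data also contain the values $w_l(x_i)$. Two sample points share a cube of one of the fine grids with probability at most $Cn^2h^{2d}\le C\nu^2$. Otherwise, given $f$ and the positions, these values are independent and uniform on circles of radii $a_l(x_i)$, under both priors. So the laws of the full data are within $C\nu$ in total variation. Choose $\nu_0$ to make this at most $1/2$, and apply Lemma \ref{lem:sep} and the second reduction of Section 2.4.
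\end{proof}

\section{Conclusions}

We have found the exact order of the minimax error for the Laplace--Beltrami eigenvalues of a uniformly sampled closed manifold, for every intrinsic dimension and every smoothness $\beta\ge2$. It is polynomially smaller than the published rates for graph Laplacians, and than the rate for estimating the manifold. With an arbitrary bounded density, the optimal exponent is that of manifold estimation.

Several questions remain. Theorem \ref{thm:wrinkle} needs $D\ge4d+4$, and we do not know whether hypersurfaces allow a better rate. The pilot is found by an exhaustive search that uses $\beta$ and $L$, so the estimator is neither practical nor adaptive. Unknown H\"older densities lie between our two theorems, and their exact rate is open. Manifolds with boundary, which are allowed in \cite{Shi}, are not treated here.

\appendix
\section*{Appendix A: Proof of Lemma \ref{lem:vol}}

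Put $t=h^2\le b$. Let grid $l$ have vertices $t(\mathbb Z^d+\frac l{d+1}(1,\dots,1))$, $l=0,\dots,d$. Each coordinate of a point is closer than $t/(2d+2)$ to the walls of at most one grid. So for some $l$ the point is at least that far from all walls of grid $l$.

We can therefore choose $t$-periodic functions $\zeta_l,\chi_l\ge0$, which are rescalings of fixed smooth functions, such that $\sum_l\zeta_l=1$, $\chi_l=1$ on the support of $\zeta_l$, and $\chi_l=0$ near the walls of grid $l$.

Let $A$ be a large constant. Put $a_l=At^\beta\chi_l$, $\epsilon=A^2h^{4s}$, and $\varphi_U=\psi_U/t$. On $U$, the coordinate $w_l$ adds to the metric the tensor
\[
\epsilon\,(t^2\,\mathrm d\chi_l^2+\chi_l^2\,\mathrm d\psi_U^2),
\]
which does not depend on $\Theta_U$.

Start with $\psi_U=x^1$ on all cubes. Call the resulting metric $g_0$, and let $Z$ be its volume element when $f=0$. Then $1\le Z\le1+C\epsilon$. Consider the defect
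\[
\mathcal B=\det g_0-Z^2\big(1+\tfrac12|\nabla f|^2\big)^2 .
\]
It is a polynomial in $\epsilon$ and the entries of $\operatorname{Re}(\nabla f\otimes\overline{\nabla f})$. It vanishes when $\nabla f=0$, and for $\epsilon=0$ it has no linear term. By \eqref{eq:f},
\[
t^i|\nabla^i\mathcal B|\le C_i(h^{4s}+\epsilon h^{2s})=C_i\,\epsilon\,(A^{-2}+h^{2s}),\qquad i\ge0 .
\]

For $l=0,\dots,d$ in turn, we change the phases of grid $l$ so as to subtract exactly $\zeta_l\mathcal B$ from the determinant. Let $g'$ be the current metric without the terms $\epsilon\chi_l^2\,\mathrm d\psi_U^2$ of that grid. Since
\[
\det(g'+\epsilon\chi_l^2\,\mathrm d\psi^2)=(1+\epsilon\chi_l^2|\mathrm d\psi|_{g'}^2)\det g'
\]
and $\chi_l^2\zeta_l=\zeta_l$, it suffices to solve on each cube the eikonal equation
\[
|\mathrm d\psi_U|_{g'}^2=|\mathrm dx^1|_{g'}^2-\frac{\zeta_l\mathcal B}{\epsilon\det g'} .
\]

Rescale the cube to unit size. Then $g'-I$ is $o(1)$ with all its derivatives, and the right side is $1+O(A^{-2})+o(1)$ in each $C^i$ norm. Prescribe $\psi_U=0$ on the hyperplane $x^1=\text{const}$ through the center. For $A$ large and $h$ small, the characteristic map from this hyperplane is $C^1$-close to the identity. It therefore gives a smooth solution on the whole cube, with every derivative bounded after rescaling. The solution depends continuously, hence measurably, on $f$. No matching between cubes is needed, since $\chi_l$ vanishes near the walls.

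After the last step the defect is $\mathcal B-\sum_l\zeta_l\mathcal B=0$. Finally $|\nabla^iw_l|\le C_iAt^{\beta-i}$ for all $i$, which gives the bounds on $w_l$. \qed

\end{document}
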